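\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\def\H{\mathcal H}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\A{\mathcal A}
\def\E{\mathcal E}
\def\GG{\mathbf G}
\def\e{\varepsilon}
\def\s{\sigma}
\def\pa{\partial}
\newcommand{\cc}{\subset\subset}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\res}{\mathbin{\llcorner}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Partial regularity for the anisotropic Griffith problem in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the crack of an almost minimizer of the Griffith energy in $\R^{n+1}$ is a $C^{1,\gamma}$ hypersurface outside a closed set of dimension less than $n$. The dimension is arbitrary, the surface energy is any elliptic anisotropy, and nothing is assumed on the topology of the crack. As in the work of De Lellis, De Rosa and Ghiraldin on the Plateau problem \cite{DDG}, Caccioppoli sets take the place of the monotonicity formula.
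\end{abstract}

\maketitle

\section{Introduction}

In the variational theory of brittle fracture \cite{FM}, a body chooses a displacement and a crack so as to minimize the sum of its linearized elastic energy and a surface energy of the crack. In a crystalline or layered material the latter depends on the direction of the crack. The regularity problem asks whether an optimal crack is, apart from a small set, a differentiable hypersurface.

For the scalar analogue, the Mumford--Shah functional, this was proved in the plane by David \cite{David} and in all dimensions by Ambrosio, Fusco and Pallara \cite{AFP97}. Bounds on the dimension of the singular set and higher integrability of the gradient followed in \cite{Rigot,DPF}, and a solution of the planar Mumford--Shah conjecture has recently appeared in \cite{Deangelis}. Less is known in elasticity. Weak minimizers exist \cite{DM,CC} and their jump sets are essentially closed \cite{CFI,CCI,FLS2}. In the plane, partial regularity was obtained for connected cracks by Babadjian, Iurlano and Lemenant \cite{BIL} (see also \cite{LL1}), and without topological assumptions by Friedrich, Labourie and Stinson \cite{FLS1}. In higher dimension, Labourie and Lemenant proved an $\e$-regularity theorem for cracks which are assumed to separate a ball \cite{LL2}, and studied limits of minimizers \cite{LL3}. These partial regularity theorems concern the isotropic surface energy. To our knowledge, partial regularity of an unconstrained minimizer has remained open in $\R^3$, even in the isotropic case.

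We prove it here in every dimension and for every elliptic anisotropy. We also show that the singular set has dimension less than that of the crack, and that the strain of a minimizer is integrable to a power larger than $2$.

The difficulty is that three tools of the scalar theory are unavailable. Inner variations involve the full gradient, which the strain does not control near an unknown crack. There is no coarea formula with which to close the holes of the crack. Finally, anisotropic energies have no monotonicity formula. De Lellis, De Rosa and Ghiraldin \cite{DDG} met the last obstacle in the Plateau problem. Their idea was to regard the components of the complement of a limit set as Caccioppoli sets, and to play ``cup'' competitors, in which one component invades a whole ball, against the density lower bound. We apply this idea to limits of cracks, grouping the components according to the rigid motion they carry. It shows that flatness persists from one scale to the next, and that every ball contains a comparable ball in which the crack is flat.

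The remaining step is a decay estimate in the tradition of De Giorgi, in the anisotropic form of \cite{Bombieri,SS}. Our competitors extend the displacement from the two sides of the crack, as in \cite{Lemenant,LL2}. The new point is that we never close the holes. We bound the surface energy from below by slicing in two directions, chosen so that both detect the jump of the displacement and their average calibrates the plane.

Section~\ref{s2} contains the definitions and the statements. The $\e$-regularity theorem is proved in Section~\ref{s3}, and Section~\ref{s4} derives the partial regularity theorem from it.

\section{Notation and main results}\label{s2}

We work in $\R^{n+1}$, $n\ge1$, and write $x=(x',x_{n+1})$ and $\nu_0=(0,\dots,0,1)$. Lebesgue measure is $|\cdot|$, the reduced boundary of $E$ is $\pa^*E$, and $\nu_S$ is a unit normal to a rectifiable set $S$. Moreover:
\begin{itemize}
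\item $B_{x,r}$ is the open ball with center $x$ and radius $r$, and $B_r:=B_{0,r}$;
\item $D_r:=\{x'\in\R^n:|x'|<r\}$, $C_r:=D_r\times\,]-r,r[$ and $\omega_n:=\H^n(D_1)$;
\item $U_r(S):=\{x:\dist(x,S)<r\}$.
\end{itemize}
A \emph{rigid motion} is an affine map $a$ with skew-symmetric gradient. The function $\xi\cdot a$ is constant on each line parallel to $\xi$. If $a\neq0$, then $\{a=0\}$ is $\H^n$-negligible, because a nonzero skew-symmetric matrix has rank at least $2$.

We denote by $GSBD^2(U)$ the set of those $u$ in Dal Maso's space $GSBD(U)$ \cite{DM} whose strain $e(u)$ is in $L^2$ and whose jump set $J_u$ has finite $\H^n$ measure. The set $J_u$ is $n$-rectifiable. The space contains $H^1$, and two of its elements can be glued along the boundary of a set of finite perimeter. We shall use the following result of Cagnetti, Chambolle and Scardia.

\begin{theorem}[{\cite[Theorem 4.1]{CCS}}]\label{t:ccs}
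For every $u\in GSBD^2(B_1)$ there are $v\in H^1(B_1;\R^{n+1})$ and a set of finite perimeter $A\subset B_1$ such that $v=u$ on $B_1\setminus A$,
\[
\H^n(\pa^*A)\le C(n)\H^n(J_u)\qquad\text{and}\qquad \int_{B_1}|e(v)|^2\le C(n)\int_{B_1}|e(u)|^2 .
\]
\end{theorem}

\begin{definition}[Elliptic pairs]
A pair $(\C,\psi)$ is \emph{elliptic} if $\C$ is a positive definite symmetric operator on symmetric matrices, $\psi$ is a norm on $\R^{n+1}$ of class $C^2$ away from the origin, and $D^2\psi(\nu)$ is positive definite on $\nu^\perp$ for every $\nu\ne0$.
\end{definition}

We fix $\alpha\in\,]0,1[$ and a compact family $\A$ of elliptic pairs, with the topology of $C^2(\pa B_1)$ for $\psi$. After enlarging it, we may assume that $\A$ is invariant under rotations. The constants $c,C$ depend only on $n,\alpha,\A$ unless we say otherwise. There are $0<\lambda\le\Lambda$ such that $\lambda\le\psi\le\Lambda$ and $|D\psi|\le\Lambda$ on $\pa B_1$ for all pairs in $\A$. By Taylor's formula near $\pm\nu_0$ and strict convexity elsewhere,
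\begin{equation}\label{e:convex}
\psi(\nu)-|D\psi(\nu_0)\cdot\nu|\ge c\,\big(1-(\nu\cdot\nu_0)^2\big)\qquad\text{for }|\nu|=1 .
\end{equation}

Let $\Omega\subset\R^{n+1}$ be open, let $M\ge0$ and put $h(r):=Mr^\alpha$. We consider coefficients $(\C_x,\psi_x)\in\A$, $x\in\Omega$, with
\[
|\C_x-\C_y|+\|\psi_x-\psi_y\|_{C^0(\pa B_1)}\le h(|x-y|),
\]
and the Griffith energy
\[
\GG(u,U):=\int_U\C_xe(u):e(u)\,dx+\int_{J_u\cap U}\psi_x(\nu_{J_u})\,d\H^n .
\]

\begin{definition}[Almost minimizers]
A map $u\in GSBD^2_{\rm loc}(\Omega)$ is an \emph{almost minimizer} if
\[
\GG(u,B_{x,r})\le\GG(w,B_{x,r})+h(r)r^n
\]
whenever $B_{x,r}\cc\Omega$, $w\in GSBD^2_{\rm loc}(\Omega)$ and $\{w\neq u\}\cc B_{x,r}$. It is a \emph{local minimizer} if this holds without the last term. Its \emph{crack} $K$ is the support in $\Omega$ of $\H^n\res J_u$.
\end{definition}

By Lemma~\ref{l:density} below, $\H^n(K\setminus J_u)=0$ and $u\in H^1_{\rm loc}(\Omega\setminus K)$. For $x\in K$, $B_{x,r}\cc\Omega$ and $|\nu|=1$ we define the flatness, the elastic energy and the excess by
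\begin{gather*}
\beta(x,r,\nu):=\frac1r\sup_{y\in K\cap B_{x,r}}|(y-x)\cdot\nu|,\qquad
W(x,r):=\frac1{r^n}\int_{B_{x,r}}|e(u)|^2,\\
\E(x,r,\nu):=W(x,r)+\frac1{r^n}\int_{K\cap B_{x,r}}\big(1-(\nu_K\cdot\nu)^2\big)\,d\H^n .
\end{gather*}
If $\beta=\beta(x,r,\nu)\le\frac12$, the two \emph{caps} $V^\pm:=\{y\in B_{x,r}:\pm(y-x)\cdot\nu>\beta r\}$ do not meet $K$. Let $a^\pm$ be the rigid motion closest to $u$ in $L^2(V^\pm)$. Korn's inequality gives
\begin{equation}\label{e:korn}
\int_{V^\pm}|u-a^\pm|^2\le Cr^{n+2}W(x,r).
\end{equation}
With $a:=a^+-a^-$ we set
\[
\kappa(x,r,\nu):=\frac{\sqrt r+r|\nabla a|}{|a(x)|}\in\,]0,\infty].
\]
Thus $\kappa$ is small when the opening of the crack is large and almost constant. It is a variant of the normalized jumps of \cite{David,Lemenant,FLS1}. All these quantities, and $h(r)$, are invariant under the rescaling $u\mapsto r^{-1/2}u(x+r\,\cdot)$.

\begin{theorem}\label{t:eps}
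There is $\e_0=\e_0(n,\alpha,\A)>0$ with the following property. Let $u$ be an almost minimizer, $x\in K$, $B_{x,r}\cc\Omega$ and $|\nu|=1$, and assume that
\begin{equation}\label{e:hyp}
\beta(x,r,\nu)+W(x,r)+\kappa(x,r,\nu)+h(r)\le\e_0 .
\end{equation}
Then $K$ coincides in $B_{x,r/32}$ with the graph of a function $f$, defined on the disc $B_{x,r/32}\cap(x+\nu^\perp)$, such that $\|\nabla f\|_\infty+r^{\alpha/2}[\nabla f]_{C^{0,\alpha/2}}\le1$.
\end{theorem}

We call $B_{x,r}$ a \emph{flat ball} if it satisfies these hypotheses for some $\nu$. Flat balls turn out to be abundant, and this gives our main result.

\begin{theorem}\label{t:main}
There are $c_1,\gamma>0$, depending only on $n,\alpha,\A$, such that the following holds for every almost minimizer $u$ with crack $K$.
\begin{itemize}
\item[(a)] If $x\in K$, $B_{x,r}\cc\Omega$ and $h(r)\le c_1$, then $B_{x,r}$ contains a flat ball of radius at least $c_1r$.
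\item[(b)] There is a relatively closed set $\Sigma\subset K$ of Hausdorff dimension at most $n-\gamma$ such that $K\setminus\Sigma$ is an embedded hypersurface of class $C^{1,\alpha/2}$.
\item[(c)] If $u$ is a local minimizer, then $e(u)\in L^p_{\rm loc}(\Omega)$ for every $p<2+2\gamma$.
\end{itemize}
\end{theorem}

Part (a), with the density bounds below, says that $K$ contains big pieces of $C^{1,\alpha/2}$ graphs. In particular $K$ is locally uniformly rectifiable. We make no claim about the optimal value of $\gamma$.

\section{Proof of Theorem \ref{t:eps}}\label{s3}

After the density bounds, we describe limits of cracks by means of Caccioppoli sets. We use this description to trap a flat crack between two Lipschitz graphs, which agree outside a set controlled by $\E$. We then prove that $\E$ decays, and iterate.

\subsection{Density bounds}
Let $B_{x,r}\cc\Omega$ and $h(r)\le1$. Replacing $u$ by $0$ in slightly smaller balls we find
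\begin{equation}\label{e:upper}
\int_{B_{x,r}}|e(u)|^2+\H^n(J_u\cap B_{x,r})\le Cr^n .
\end{equation}
Let $\GG^x$ be the energy with coefficients frozen at $x$. On $B_{x,r}$ we have $|\GG-\GG^x|\le Ch(r)\GG^x$. Competitors with more frozen energy than $u$ can be disregarded, so \eqref{e:upper} shows that $u$ minimizes $\GG^x$ in $B_{x,r}$ up to an error $Ch(r)r^n$.

We use this as follows. Let $A_s\cc B_{x,r}$ be a family of concentric balls $B_{z,s}$, or of cylinders $C_s$, and let $w\in GSBD^2$ on their union. For a.e.\ $s$, the boundary $\pa A_s$ meets $J_u\cup J_w$ in a null set, and $\H^n$-almost all its points are points of approximate continuity of $u$ and $w$. Replacing $u$ by $w$ in $A_s$ we obtain, for a.e.\ $s$,
\begin{equation}\label{e:comp}
\GG^x(u,A_s)\le\GG^x(w,A_s)+\Lambda\,\H^n\big(\{u\neq w\}\cap\pa A_s\big)+Ch(r)r^n .
\end{equation}
When we deal with a sequence $u_j$ in a ball centered at the origin, $\GG_j$ denotes the energy frozen at $0$ and $(\C_j,\psi_j)$ its coefficients. We always pass to a subsequence with $(\C_j,\psi_j)\to(\C,\psi)\in\A$.

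The next lemma is essentially known \cite{CCI,FLS2}. We include the argument, which goes back to \cite{DCL}, to cover our coefficients.

\begin{lemma}[Density bounds]\label{l:density}
There are $c_0,h_0\in\,]0,1]$ such that $\H^n(J_u\cap B_{x,r})\ge c_0r^n$ whenever $x\in K$, $B_{x,r}\cc\Omega$ and $h(r)\le h_0$. Moreover $\H^n(K\setminus J_u)=0$ and $u\in H^1_{\rm loc}(\Omega\setminus K)$.
\end{lemma}

\begin{proof}
Let $m(x,r)$ be the left-hand side of \eqref{e:upper} divided by $r^n$. We claim that there is $C_*$ such that, for each $\theta\in\,]0,\frac14[$ and suitable $\e(\theta),C(\theta)>0$,
\begin{equation}\label{e:dcl}
m(x,\theta r)\le C_*\theta\,m(x,r)+C(\theta)h(r)
\end{equation}
whenever $\H^n(J_u\cap B_{x,r})\le\e(\theta)r^n$ and $h(r)\le1$.

Otherwise, after rescaling, there are counterexamples $u_j$ in $B_1$ with $\H^n(J_{u_j}\cap B_1)\to0$ and $h_j(1)=o(m_j)$, where $m_j:=m_j(0,1)$. Let $v_j$ be given by Theorem~\ref{t:ccs}. By the isoperimetric inequality, $|\{u_j\ne v_j\}|=o(m_j)$. For suitable rigid motions $a_j$ and along a subsequence, $\hat v_j:=m_j^{-1/2}(v_j-a_j)\rightharpoonup v$ in $H^1(B_1)$, and $|\nabla\hat v_j|^2dx$ converges to a measure $\pi$.

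Fix $s<1$ with $\pi(\pa B_s)=0$, and $\varphi\in H^1$ with $\{\varphi\ne v\}\cc B_s$. Take $s'<s<t$ close to $s$, and $\zeta\in C_c^\infty(B_s;[0,1])$ equal to $1$ on $B_{s'}$. Apply \eqref{e:comp} to $w_j:=v_j+\zeta\sqrt{m_j}\,(\varphi-\hat v_j)$, at a radius in $]s,t[$ for which the boundary term is $o(m_j)$. The layer $B_t\setminus B_{s'}$ contributes at most $C\pi(\overline{B_t}\setminus B_{s'})m_j+o(m_j)$. Letting $s',t\to s$ we get the second inequality in
\[
\int_{B_s}\C e(v):e(v)\le\limsup_j\frac{\GG_j(u_j,B_s)}{m_j}\le\int_{B_s}\C e(\varphi):e(\varphi).
\]
The first holds because $1_{\{u_j=v_j\}}e(\hat v_j)\rightharpoonup e(v)$. Hence $v$ solves $\operatorname{div}\C e(v)=0$, and $|e(v)|\le C$ on $B_{1/2}$. The choice $\varphi=v$, $s\in\,]\theta,2\theta[$ gives $\limsup_j m_j(0,\theta)/m_j\le C\theta$, a contradiction if $C_*>C$.

Now fix $\theta$ with $C_*\theta\le\frac12$. Using \eqref{e:upper}, fix $\theta_1$ so small that $C_*\theta_1m\le\e(\theta)/2$ for all balls with $h\le1$. Suppose $\H^n(J_u\cap B_{x,r})<c_0r^n$ and $h(r)\le h_0$, with $c_0,h_0$ small. For each $y\in B_{x,r/2}$, \eqref{e:dcl} with $\theta_1$ gives $m(y,\theta_1r/2)\le\e(\theta)$. Iterating \eqref{e:dcl} with $\theta$, we find that $m(y,\theta^k\theta_1r/2)$ stays below $\e(\theta)$ and tends to $0$. So the rectifiable set $J_u$ has density zero throughout $B_{x,r/2}$, and $x\notin K$.

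Finally, $J_u$ has density zero at $\H^n$-a.e.\ point outside $J_u$, whence $\H^n(K\setminus J_u)=0$. The last assertion follows from Theorem~\ref{t:ccs}.
\end{proof}

From now on all balls $B_{x,r}$ are compactly contained in $\Omega$ and satisfy $h(r)\le h_0$.

\subsection{Limits of cracks and Caccioppoli sets}
Let $u_j$ be almost minimizers in neighborhoods of $\overline{B_1}$, with $h_j(1)\to0$. Along a subsequence their cracks $K_j$ converge in $B_1$, in the sense of Kuratowski, to a relatively closed set $K$. By \eqref{e:upper} and Lemma~\ref{l:density}, $K$ is the support of a limit of $\H^n\res K_j$ which satisfies upper and lower density bounds. Therefore
\begin{equation}\label{e:ahlfors}
cs^n\le\H^n(K\cap B_{z,s})\le Cs^n\qquad\text{if }z\in K\text{ and }B_{z,2s}\subset B_1 .
\end{equation}
We call the sequence \emph{rigid} if, in addition, $e(u_j)\to0$ in $L^2_{\rm loc}(B_1\setminus K)$. Elastic energy is allowed to concentrate on $K$.

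The following proposition adapts the argument of \cite[Section 3]{DDG}. For Mumford--Shah minimizers, partitions arise as limits in \cite{AFH}.

\begin{proposition}[Phases]\label{p:phases}
Along a subsequence of a rigid sequence, $B_1\setminus K$ is partitioned into at most countably many open sets $E_i$, the \emph{phases}, and there are rigid motions $a^i_j$ with the following properties.
\begin{itemize}
\item[(a)] $u_j-a_j^i\to0$ in $H^1_{\rm loc}(E_i)$. If $i\ne k$, then $a_j^i-a_j^k=d_j^{ik}(a^{ik}+o(1))$, where $\liminf_jd_j^{ik}>0$ and $a^{ik}$ is a nonzero rigid motion.
\item[(b)] The phases are Caccioppoli sets in $B_1$. The set $I:=B_1\cap\bigcup_i\pa^*E_i$ satisfies, for every $\xi\in\R^{n+1}$ and every open $U\cc B_1$,
\[
\int_{I\cap U}|\xi\cdot\nu_I|\,d\H^n\le\liminf_j\int_{K_j\cap U}|\xi\cdot\nu_{K_j}|\,d\H^n .
\]
\item[(c)] Let $H$ be an open half-space or $\R^{n+1}$, and let $Y:=(H\cap E_i)\cup(E_k\setminus H)$. For $z\in B_1$ and a.e.\ $s<1-|z|$,
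\[
\limsup_j\GG_j(u_j,B_{z,s})\le\int_{\pa H\cap B_{z,s}}\psi(\nu_{\pa H})\,d\H^n+\Lambda\H^n(\pa B_{z,s}\setminus Y).
\]
\item[(d)] $K$ is the closure of $I$ in $B_1$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) By Korn's inequality on chains of balls, each component of $B_1\setminus K$ carries a sequence of rigid motions whose difference from $u_j$ tends to $0$ in $H^1_{\rm loc}$ of that component. Pass to a subsequence along which, for any two components, the norm of the difference of the two sequences converges in $[0,\infty]$. If the limit is not zero, we also require the normalized difference to converge. Call two components equivalent if the limit is zero, and let the $E_i$ be the unions of the equivalence classes.

\medskip
(b) We have $B_1\cap\pa E_i\subset K$, so $E_i$ has locally finite perimeter by \eqref{e:ahlfors} and \cite[Proposition 3.62]{AFP}. By continuity it is enough to consider unit vectors $\xi$ for which no function $\xi\cdot a^{ik}$ vanishes identically. Take a subsequence which attains the lower limit and along which the convergences in (a) hold almost everywhere. Almost every line $L$ parallel to $\xi$ has these properties:
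\begin{itemize}
\item $K\cap L\cap U$ is finite, and $I\cap L\cap U$ consists of the points where the phase changes along $L$ \cite[Theorem 3.108]{AFP};
\item $u_j-a_j^i\to0$ a.e.\ on $L\cap E_i$, and each $\xi\cdot a^{ik}$ is a nonzero constant on $L$;
\item $\xi\cdot u_j$ is locally absolutely continuous on $(L\cap B_1)\setminus K_j$, with derivative $e(u_j)\xi\cdot\xi$.
\end{itemize}
For $\tau>0$ we claim that
\begin{equation}\label{e:line}
\#(I\cap L\cap U)\le\liminf_j\Big(\#(K_j\cap L\cap U)+\tau\int_{L\cap U}|e(u_j)|^2\,d\H^1\Big).
\end{equation}
We may assume that the right-hand side is a finite limit, so that the integrals are bounded by some $T$. Let $z\in I\cap L\cap U$, and let $p,q\in L$ be points of convergence close to $z$ and on opposite sides of it. By (a), $\liminf_j|\xi\cdot(u_j(p)-u_j(q))|$ is bounded below by a positive number independent of $p$ and $q$. If $K_j$ misses the segment $[p,q]$, the same difference is at most $(T|p-q|)^{1/2}$. So, once $|p-q|$ is small, $K_j$ meets $[p,q]$ for all large $j$. This proves \eqref{e:line}. Integrate over $L$, use Fatou's lemma, the area formula and \eqref{e:upper}, and let $\tau\to0$.

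\medskip
(c) Take cutoffs $\zeta_i\in C_c^\infty(E_i)$ and $\zeta_k\in C_c^\infty(E_k)$, and set
\[
w_j:=1_H\big(a_j^i+\zeta_i(u_j-a^i_j)\big)+1_{\R^{n+1}\setminus H}\big(a_j^k+\zeta_k(u_j-a_j^k)\big).
\]
For large $j$ we have $J_{w_j}\subset\pa H$, and $e(w_j)\to0$ in $L^2(B_1)$. Moreover $w_j=u_j$ on $H\cap\{\zeta_i=1\}$ and on $\{\zeta_k=1\}\setminus H$. Apply \eqref{e:comp} and let $j\to\infty$. Then let the sets $\{\zeta_i=1\}$ and $\{\zeta_k=1\}$ exhaust $E_i$ and $E_k$.

\medskip
(d) Clearly $I\subset K$. Suppose that a ball centered at $z\in K$ does not meet $I$. Since $|K|=0$, one phase has full measure in that ball. Then (c) with $H=\R^{n+1}$, which is the cup competitor of \cite{DDG}, gives $\GG_j(u_j,B_{z,s})\to0$ for a.e.\ small $s$. This contradicts Lemma~\ref{l:density}.
\end{proof}

\begin{lemma}[Flat limits]\label{l:flat}
There is $\eta_0\in\,]0,\frac1{16}]$ such that the following holds. Consider a rigid sequence with $0\in K\subset\{|x_{n+1}|\le\eta\}$, where $0<\eta\le\eta_0$, and set $t_j:=1-(\nu_{K_j}\cdot\nu_0)^2$. Then
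\begin{equation}\label{e:flat}
\limsup_j\Big(\int_{B_{1/2}}|e(u_j)|^2+\int_{K_j\cap B_{1/2}}t_j\,d\H^n\Big)\le C\eta .
\end{equation}
If moreover $\int_{K_j\cap B_1}t_j\,d\H^n\to0$, then $K=D_1\times\{0\}$.
\end{lemma}

\begin{proof}
We may pass to subsequences and use Proposition~\ref{p:phases}. The connected sets $B_1\cap\{\pm x_{n+1}>\eta\}$ lie in phases $E_i$ and $E_k$. Fix a generic $s\in\,]\frac12,\frac34[$. If $i=k$, part (c) with $H=\R^{n+1}$ gives $\limsup_j\GG_j(u_j,B_s)\le C\eta$, against Lemma~\ref{l:density} when $\eta_0$ is small. So $i\ne k$. Part (c) with $H=\{x_{n+1}>0\}$ gives
\begin{equation}\label{e:one}
\limsup_j\GG_j(u_j,B_s)\le\psi(\nu_0)\omega_ns^n+C\eta .
\end{equation}
Let $\xi:=D\psi(\nu_0)$, so that $\xi\cdot\nu_0=\psi(\nu_0)$. Every line parallel to $\xi$ through $D_{s-C\eta}\times\{0\}$ passes from $E_k$ to $E_i$ inside $B_s$. By (b),
\[
\liminf_j\int_{K_j\cap B_s}|\xi\cdot\nu_{K_j}|\ge\int_{I\cap B_s}|\xi\cdot\nu_I|\ge\psi(\nu_0)\omega_ns^n-C\eta .
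\]
Subtracting this from \eqref{e:one} and using \eqref{e:convex} we obtain \eqref{e:flat}.

Under the last assumption, (b) applied to horizontal vectors shows that each $1_{E_i}$ depends only on $x_{n+1}$. Thus $I$ is a union of horizontal sections of $B_1$. If there were two of them, (b) would give
\[
\liminf_j\GG_j(u_j,B_s)\ge2\psi(\nu_0)\omega_n(s^2-\eta^2)^{n/2},
\]
contradicting \eqref{e:one} for small $\eta_0$. By (d), $K$ is a single section, and it contains $0$.
\end{proof}

We can now pass flatness and opening to smaller balls.

\begin{lemma}\label{l:height}
For every $\eta>0$ there is $\delta(\eta)>0$ such that the following holds. If $x\in K$, $\beta(x,r,\nu)\le\eta_0$ and $\E(x,r,\nu)+h(r)\le\delta(\eta)$, then
\[
K\cap B_{x,r/2}\subset U_{\eta r}(x+\nu^\perp)\qquad\text{and}\qquad(x+\nu^\perp)\cap B_{x,r/2}\subset U_{\eta r}(K).
\]
\end{lemma}

\begin{proof}
A sequence of counterexamples, rescaled and rotated, has a rigid subsequence. This contradicts the last part of Lemma~\ref{l:flat}.
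\end{proof}

\begin{lemma}\label{l:jump}
Let $\theta\in\,]0,\frac12]$. Assume that $\beta(x,r,\nu)\le\theta/8$, that $\kappa(x,r,\nu)\le\frac18$, and that $W(x,r)$ is small enough in terms of $\theta$. If $y\in K\cap B_{x,r/2}$, $|\nu'-\nu|\le\frac18$ and $\beta(y,\theta r,\nu')\le\frac12$, then $\kappa(y,\theta r,\nu')\le\kappa(x,r,\nu)$.
\end{lemma}

\begin{proof}
Let $x=0$ and $r=1$, and let $a$ and $\tilde a$ be the differences of rigid motions associated with the two balls. The balls with centers $y\pm\frac34\theta\nu'$ and radius $\theta/8$ lie in the corresponding caps of both. By \eqref{e:korn},
\[
|a-\tilde a|+|\nabla a-\nabla\tilde a|\le C(\theta)W(0,1)^{1/2}\le\tfrac1{10}\qquad\text{on }B_1 .
\]
Hence $\sqrt\theta+\theta|\nabla\tilde a|\le\frac45(1+|\nabla a|)$, while $|\tilde a(y)|\ge|a(0)|-(1+|\nabla a|)\ge\frac78|a(0)|$.
\end{proof}

\subsection{Lipschitz approximation}
Set $\ell:=\lambda/(10\Lambda)$. In the next statement $\beta,\kappa,\E$ are evaluated at $(0,16,\nu_0)$, and we put $b:=16\beta$, $\psi:=\psi_0$ and $t_K:=1-(\nu_K\cdot\nu_0)^2$.

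\begin{proposition}\label{p:lip}
Assume that $0\in K$ and that $\beta+\kappa+\E+h(16)$ is sufficiently small. Then there are a compact set $G\subset K$ and $\ell$-Lipschitz functions $f^-\le f$ from $\R^n$ to $[-b,b]$ such that, with
\begin{gather*}
K':=(K\cap C_2)\setminus G,\qquad N:=D_1\setminus\{y':y\in G\},\\
Z:=\{x:f^-(x')\le x_{n+1}\le f(x')\},
\end{gather*}
the following hold.
\begin{itemize}
\item[(a)] $G$ lies on the graph of $f$, $K\cap C_2\subset Z$, and $f^-=f$ on $D_1\setminus N$.
\item[(b)] $\H^n(K')+\H^n(N)+\int_{D_1}|\nabla f|^2\le C\E$.
\item[(c)] For $s\in[\frac12,1]$,
\[
\int_{N\cap D_s}D\psi(\nu_0)\cdot(-\nabla f,1)\,dx'\le\int_{K'\cap C_{s+Cb}}\big(\psi(\nu_K)-c\,t_K\big)\,d\H^n+C\kappa^2\E .
\]
\item[(d)] There are $u^\pm\in H^1(C_1;\R^{n+1})$ and rigid motions $\bar a^\pm$ such that $u^+=u$ above $Z$, $u^-=u$ below $Z$, and $\|u^\pm-\bar a^\pm\|_{H^1(C_1)}^2\le C\E$.
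\end{itemize}
\end{proposition}

\begin{proof}
\textit{Step 1: the graphs.} Fix $\eta$ with $2\eta\le\min\{\eta_0,\ell/4\}$, and let $\delta:=\delta(\eta)/2$. Let $G$ be the set of $y\in K\cap\overline{C_2}$ such that $\E(y,\rho,\nu_0)\le\delta$ for all $\rho\le8$. This set is compact. Vitali's covering theorem and \eqref{e:upper} give $\H^n(K')\le C\E$.

For $y\in G$ we have $\beta(y,8,\nu_0)\le4\beta\le2\eta$. By Lemma~\ref{l:height} and induction, $\beta(y,2^{3-k},\nu_0)\le2\eta$ for all $k\ge0$. It follows that $|z_{n+1}-y_{n+1}|\le4\eta|z-y|$, and hence
\[
|z_{n+1}-y_{n+1}|\le\ell|z'-y'|\qquad\text{for }y\in G,\ z\in K\cap\overline{C_2};
\]
indeed $4\eta\le\ell/2\le\frac12$. Property (a) is therefore satisfied by
\begin{align*}
f(x')&:=\min\Big\{b,\ \inf_{y\in G}\big(y_{n+1}+\ell|x'-y'|\big)\Big\},\\
f^-(x')&:=\max\Big\{-b,\ \sup_{y\in G}\big(y_{n+1}-\ell|x'-y'|\big)\Big\}.
\end{align*}

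The parts of $C_1$ above and below $Z$ do not meet $K$. For $b\le\frac1{10}$ they are star-shaped with respect to the balls $B_{\pm\nu_0/2,\,1/10}$. So Korn's inequality holds on them with a uniform constant \cite{KO}, and provides $\bar a^\pm$. We extend $u-\bar a^+$ below the graph of $f$ by composing it with the map $x\mapsto(x',f(x')+\frac12(f(x')-x_{n+1}))$, and we treat $u-\bar a^-$ in the same way. This proves (d).

\medskip
\textit{Step 2: two slicing directions.} Let $\xi_0:=D\psi(\nu_0)$, and let $a=a^+-a^-$ be associated with $(0,16,\nu_0)$. Put $\tau:=0$ if $|\xi_0\cdot a(0)|\ge\frac\lambda4|a(0)|$, and $\tau:=\frac\lambda2a(0)/|a(0)|$ otherwise. Both vectors $\xi=\xi_0\pm\tau$ satisfy
\[
|\xi|\le2\Lambda,\qquad\xi\cdot\nu_0\ge\tfrac\lambda2,\qquad|\xi\cdot a(0)|\ge\tfrac\lambda4|a(0)| .
\]
On $B_{16}$ we have $|a-a(0)|\le\kappa|a(0)|$, and $|a(0)|\ge1/\kappa$. Thus, for small $\kappa$,
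\begin{equation}\label{e:detect}
|\xi\cdot a|\ge c/\kappa\qquad\text{on }B_{16}.
\end{equation}
By the choice of $\ell$, a line parallel to $\xi$ meets the graph of $f$ exactly once, and $\xi\cdot(-\nabla f,1)\ge\lambda/4$.

Let $\hat\xi:=\xi/|\xi|$. For $z$ on the graph of $f$ over $N\cap D_s$, consider the segment $S_z:=\{z+t\hat\xi:|t|\le\frac12\}\subset C_2$. Suppose first that $S_z$ contains a point $y\in K$. Then $y\notin G$, since otherwise $y$ would lie on the graph and so equal $z$. Also $|y_{n+1}|\le b$. Hence $y\in K'\cap C_{s+Cb}$.

Suppose next that $S_z\cap K=\emptyset$. For $t\in\,]\frac14,\frac12[$ the points $p^\pm:=z\pm t\hat\xi$ lie in the caps $V^\pm$, if $b$ is small. Since $\hat\xi\cdot a^-(p^-)=\hat\xi\cdot a^-(p^+)$, for almost all such segments and a.e.\ $t$ we have
\[
|\hat\xi\cdot a(p^+)|\le|u(p^+)-a^+(p^+)|+|u(p^-)-a^-(p^-)|+\int_{S_z}|e(u)|\,d\H^1 .
\]
Square this and integrate in $t$ and over the lines. By \eqref{e:detect} and \eqref{e:korn}, the projection on $\xi^\perp$ of the segments missing $K$ has measure at most $C\kappa^2\E$.

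The two cases and the area formula give
\[
\int_{N\cap D_s}\xi\cdot(-\nabla f,1)\,dx'\le\int_{K'\cap C_{s+Cb}}|\xi\cdot\nu_K|\,d\H^n+C\kappa^2\E .
\]
With $s=1$ we get $\H^n(N)\le C\E$. Since $|\nabla f|^2\le Ct_K$ a.e.\ on $G$, (b) follows. Finally we average the inequality over $\xi=\xi_0\pm\tau$. On the left we obtain $\xi_0$. On the right, by \eqref{e:convex} and $|\tau|\le\lambda/2$,
\[
\tfrac12\big(|(\xi_0+\tau)\cdot\nu_K|+|(\xi_0-\tau)\cdot\nu_K|\big)=\max\{|\xi_0\cdot\nu_K|,|\tau\cdot\nu_K|\}\le\psi(\nu_K)-c\,t_K .
\]
This proves (c).
\end{proof}

\subsection{Decay of the excess}

\begin{proposition}\label{p:decay}
There is $C_*$ such that, for every $\theta\in\,]0,\frac1{64}[$, there are $\e(\theta),C(\theta)>0$ with the following property. If $x\in K$ and each of $\beta(x,r,\nu)$, $\kappa(x,r,\nu)$, $\E(x,r,\nu)$, $h(r)$ is at most $\e(\theta)$, then there is a unit vector $\nu'$ with
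\[
|\nu'-\nu|^2\le C_*\E(x,r,\nu),\qquad\E(x,\theta r,\nu')\le C_*\theta\,\E(x,r,\nu)+C(\theta)h(r).
\]
\end{proposition}

\begin{proof}
Suppose the statement fails for some $\theta$. We obtain counterexamples $u_j$, with $(x,r,\nu)=(0,16,\nu_0)$, for $\e(\theta)=1/j$ and $C(\theta)=j$. Put $\s_j^2:=\E_j(0,16,\nu_0)$. The choice $\nu'=\nu_0$ shows that $\s_j>0$ and $h_j(16)=o(\s_j^2)$. We apply Proposition~\ref{p:lip} and add an index $j$ to the objects it provides. Since $b_j\to0$,
\begin{equation}\label{e:gap}
|Z_j\cap C_1|\le2b_j\H^n(N_j)=o(\s_j^2).
\end{equation}

\textit{Step 1: linearization.} Let $m_j$ be the mean of $f_j$ on $D_1$. Along a subsequence,
\[
\hat f_j:=\frac{f_j-m_j}{\s_j}\rightharpoonup f_\infty\ \text{ in }H^1(D_1),\qquad v_j^\pm:=\frac{u_j^\pm-\bar a_j^\pm}{\s_j}\rightharpoonup v^\pm\ \text{ in }H^1(C_1),
\]
with strong convergence in $L^2$ and with limits of norm at most $C$. Write $e(v):=e(v^\pm)$ on $\{\pm x_{n+1}>0\}$. Then $\s_j^{-1}e(u_j)\rightharpoonup e(v)$ in $L^2(C_1)$. Since $\H^n(N_j)\to0$, we also have $p_j:=1_{D_1\setminus N_j}\nabla\hat f_j\rightharpoonup\nabla f_\infty$ in $L^2(D_1)$.

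We may assume that the bounded measures
\[
\big(|\nabla v_j^+|^2+|\nabla v_j^-|^2\big)dx+\s_j^{-2}\H^n\res K_j'+\big(|\nabla\hat f_j|^2+\s_j^{-2}1_{N_j}\big)\H^n\res(D_1\times\{0\})
\]
converge in $C_1$ to a measure $\pi$. Fix $s\in\,]\frac12,1[$ with $\pi(\pa C_s)=0$.

Let $\xi_j:=D\psi_j(\nu_0)$ and $\Phi_j(p):=\psi_j(-p,1)-\xi_j\cdot(-p,1)$. Then $\Phi_j(0)=0$, $D\Phi_j(0)=0$ and $0\le D^2\Phi_j\le C$, while $D^2\Phi_j(p)\ge c$ for $|p|\le1$. The functions $\s_j^{-2}\Phi_j(\s_j\,\cdot)$ converge in $C^2_{\rm loc}$ to a positive definite quadratic form $Q$. Define
\begin{align*}
\mathcal Q(\varphi,g)&:=\sum_\pm\int_{C_s\cap\{\pm x_{n+1}>0\}}\C e(\varphi^\pm):e(\varphi^\pm)+\int_{D_s}Q(\nabla g),\\
X_j(\rho)&:=\s_j^{-2}\Big(\GG_j(u_j,C_\rho)-\int_{D_\rho}\xi_j\cdot(-\nabla f_j,1)\,dx'\Big).
\end{align*}
Splitting $K_j$ into $G_j$ and $K_j'$ we have, for $\rho\in[s,1]$,
\begin{equation}\label{e:split}
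\begin{split}
\s_j^2X_j(\rho)={}&\int_{C_\rho}\C_je(u_j):e(u_j)+\int_{D_\rho}\Phi_j(\s_jp_j)\\
&+\int_{K_j'\cap C_\rho}\psi_j(\nu_{K_j})\,d\H^n-\int_{N_j\cap D_\rho}\xi_j\cdot(-\nabla f_j,1)\,dx' .
\end{split}
\end{equation}

\textit{Step 2: lower bound.} We show that
\begin{equation}\label{e:low}
X_j(s)\ge\mathcal Q(v,f_\infty)+cR_j-o(1),
\end{equation}
where
\[
R_j:=\int_{C_s}|\s_j^{-1}e(u_j)-e(v)|^2+\int_{D_s}|p_j-\nabla f_\infty|^2+\s_j^{-2}\int_{K_j'\cap C_s}t_{K_j}\,d\H^n .
\]
For the first term in \eqref{e:split}, expand the quadratic form around $e(v)$ and use weak convergence. For the second, let $q_j$ equal $\nabla f_\infty$ where $|\nabla f_\infty|\le\s_j^{-1/2}$, and $0$ elsewhere. Uniform convexity gives
\[
\s_j^{-2}\Phi_j(\s_jp_j)\ge\s_j^{-2}\Phi_j(\s_jq_j)+\s_j^{-1}D\Phi_j(\s_jq_j)\cdot(p_j-q_j)+c|p_j-q_j|^2 .
\]
By dominated convergence, the first summand tends to $Q(\nabla f_\infty)$ in $L^1$, and $\s_j^{-1}D\Phi_j(\s_jq_j)$ converges strongly in $L^2$. Since $p_j-q_j\rightharpoonup0$, the integral of the second summand tends to $0$.

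By Proposition~\ref{p:lip}(c), the second line of \eqref{e:split}, for $\rho=s$, is at least
\[
c\int_{K_j'\cap C_s}t_{K_j}\,d\H^n-C\H^n\big(K_j'\cap C_{s+Cb_j}\setminus C_s\big)-C\kappa_j^2\s_j^2 .
\]
The last two terms are $o(\s_j^2)$, because $\pi(\pa C_s)=0$ and $\kappa_j\to0$. This proves \eqref{e:low}.

\medskip
\textit{Step 3: upper bound.} Let $\varphi^\pm\in H^1(C_1;\R^{n+1})$ and $g\in H^1(D_1)$ agree with $v^\pm$ and $f_\infty$ outside compact subsets of $C_s$ and $D_s$. We claim that
\begin{equation}\label{e:up}
\limsup_jX_j(s)\le\mathcal Q(\varphi,g).
\end{equation}
Take $s'<s<t$ so close to $s$ that those compact sets lie in $C_{s'}$ and $D_{s'}$. Take cutoffs $\zeta\in C_c^\infty(C_s;[0,1])$ and $\chi\in C^\infty_c(D_s;[0,1])$, equal to $1$ on $C_{s'}$ and $D_{s'}$ respectively. Let $g^j$ be the truncation of $g$ at the levels $\pm\s_j^{-1/2}$, and set
\[
g_j:=f_j+\s_j\chi\,(g^j-\hat f_j),\qquad w_j^\pm:=u_j^\pm+\s_j\zeta\,(\varphi^\pm-v_j^\pm).
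\]
Then $g_j\in H^1(D_1)$ and $g_j\to0$ uniformly. Let $w_j$ equal $w_j^+$ above the graph of $g_j$, and $w_j^-$ below it. The surface energy of $w_j$ in $C_\rho$ is at most $\int_{D_\rho}\psi_j(-\nabla g_j,1)$.

For large $j$ we have $w_j=u_j$ on $C_1\setminus(C_s\cup Z_j)$. By \eqref{e:gap} there is $\rho_j\in\,]s,t[$ for which \eqref{e:comp} holds on $C_{\rho_j}$, with a boundary term $o(\s_j^2)$. Since $g_j-f_j$ has compact support in $D_s$, the integrals of $\xi_j\cdot(-\nabla g_j,1)$ and of $\xi_j\cdot(-\nabla f_j,1)$ over $D_{\rho_j}$ coincide. Therefore
\[
X_j(\rho_j)\le\s_j^{-2}\int_{C_t}\C_je(w_j):e(w_j)+\s_j^{-2}\int_{D_t}\Phi_j(\nabla g_j)+o(1).
\]
On $C_{s'}$ we have $e(w_j^\pm)=\s_je(\varphi^\pm)$, and on $D_{s'}$ we have $\nabla g_j=\s_j\nabla g^j$. By dominated convergence, these sets contribute at most $\mathcal Q(\varphi,g)+o(1)$.

On the remaining layers $\varphi^\pm-v_j^\pm\to0$ and $g^j-\hat f_j\to0$ in $L^2$, so the terms containing $\nabla\zeta$ and $\nabla\chi$ vanish in the limit. The layers thus contribute at most $C\pi(\overline{C_t}\setminus C_{s'})+o(1)$. Finally, \eqref{e:split} gives
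\[
X_j(s)\le X_j(\rho_j)+C\s_j^{-2}\H^n(N_j\cap D_t\setminus D_s),
\]
and the last term obeys the same bound as the layers. Letting $s',t\to s$ we obtain \eqref{e:up}.

\medskip
\textit{Step 4: conclusion.} By \eqref{e:low} and \eqref{e:up}, $R_j\to0$ and $(v,f_\infty)$ minimizes $\mathcal Q$ under compactly supported perturbations. So $f_\infty$ solves an elliptic equation with constant coefficients. Each $v^\pm$ solves $\operatorname{div}\C e(v^\pm)=0$ in its half-cylinder, with zero traction on $\{x_{n+1}=0\}$. The standard estimates, obtained from Korn's inequality and tangential difference quotients, give
\[
|e(v)|\le C\ \text{ on }C_{1/4},\qquad|\nabla f_\infty|+|D^2f_\infty|\le C\ \text{ on }D_{1/4}.
\]
Let $\nu_j'$ be the unit vector in the direction of $(-\s_j\nabla f_\infty(0),1)$, so that $|\nu_j'-\nu_0|\le C\s_j$. The quantity $1-(\nu_{K_j}\cdot\nu_j')^2$ is at most $\s_j^2|p_j-\nabla f_\infty(0)|^2$ a.e.\ on $G_j\cap C_1$, and at most $2t_{K_j}+C\s_j^2$ on $K_j'$. Since $R_j\to0$ and $\H^n(K_j')\to0$,
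\[
\limsup_j\s_j^{-2}\E_j(0,16\theta,\nu_j')\le C\theta+C\theta^2 .
\]
The constants do not depend on $\theta$, so this is a contradiction if $C_*$ is large.
\end{proof}

\subsection{Proof of Theorem \ref{t:eps}: iteration}
Let $x=0$ and $\nu=\nu_0$. Fix $\theta<\frac1{64}$ with $C_*\theta\le\theta^\alpha/2$. Put $\e:=\min\{\e(\theta),\eta_0,\theta/100\}$ and $\eta:=\theta\e/2$. We shall take $\delta>0$ small in terms of these numbers, and then $\e_0$ small in terms of $\delta$.

By \eqref{e:flat} and compactness, $\E(0,r/2,\nu_0)\le2^{-n}\delta$ if $\e_0$ is small. Fix $y\in K\cap B_{r/4}$ and let $r_k:=\theta^kr/4$. We construct unit vectors $\nu_k$, starting from $\nu_0$, such that
\begin{equation}\label{e:iter}
\beta(y,r_k,\nu_k)\le\e,\qquad\kappa(y,r_k,\nu_k)\le\e_0,\qquad\E(y,r_k,\nu_k)\le\delta\theta^{k\alpha},
\end{equation}
and $|\nu_{k+1}-\nu_k|^2\le C_*\delta\theta^{k\alpha}$.

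For $k=0$, \eqref{e:iter} follows from \eqref{e:hyp} and Lemma~\ref{l:jump}. Assume it for $k$. Proposition~\ref{p:decay} gives $\nu_{k+1}$ and the bound on $\E$, since $C(\theta)h(r_k)\le C(\theta)\e_0\theta^{k\alpha}\le\delta\theta^{(k+1)\alpha}/2$. Lemma~\ref{l:height}, applied at $(y,r_k,\nu_k)$, gives
\[
\beta(y,r_{k+1},\nu_{k+1})\le\eta/\theta+|\nu_{k+1}-\nu_k|\le\e .
\]
Lemma~\ref{l:jump} gives the bound on $\kappa$. This completes the construction. Note that $|\nu_k-\nu_0|\le C\sqrt\delta$.

Let $y,z\in K\cap B_{r/8}$ be distinct, and choose $k$ with $r_{k+1}\le|y-z|<r_k$. Then
\[
|z_{n+1}-y_{n+1}|\le(\e/\theta+C\sqrt\delta)|z-y|\le|z-y|/10 .
\]
Thus $K\cap B_{r/8}$ is the graph of a $\frac19$-Lipschitz function $f$ over a set $S\subset\R^n$ containing $0$. The set $S\cap\overline{D_{r/16}}$ is compact, because $|f|\le\e_0r$.

Suppose that some $p\in D_{r/32}$ is not in $S$. Let $y'\in S$ be closest to $p$, and let $y:=(y',f(y'))$. For large $k$, consider the point $q\in y+\nu_k^\perp$ for which $q'$ lies on the segment $[y',p]$ at distance $r_k/4$ from $y'$. It belongs to $B_{y,r_k/2}$, so by Lemma~\ref{l:height} there is a point of $K$ within $\eta r_k<r_k/4$ of $q$. The projection of that point is closer to $p$ than $y'$, which is absurd. Hence $D_{r/32}\subset S$.

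Finally, the bound on $\E$ in \eqref{e:iter} yields, for $y'\in D_{r/32}$ and $\rho\le r/16$,
\[
\min_{p\in\R^n}\int_{D_{r/32}\cap(y'+D_\rho)}|\nabla f-p|^2\le C\delta\,(\rho/r)^\alpha\rho^n .
\]
Campanato's criterion gives $r^{\alpha/2}[\nabla f]_{C^{0,\alpha/2}}\le C\sqrt\delta\le\frac12$. \qed

\section{Proof of Theorem \ref{t:main}}\label{s4}

Part (a) rests on a second use of Proposition~\ref{p:phases}. Parts (b) and (c) follow from it by the porosity method of \cite{Rigot,DPF}.

\begin{proof}[Proof of Theorem \ref{t:main}]
(a): Suppose not. After rescaling, there are almost minimizers $u_j$ with $0\in K_j$ and $h_j(1)\le1/j$, for which $B_1$ contains no flat ball of radius at least $1/j$.

\medskip
\textit{Step 1: reduction to a rigid sequence.} We may assume that $K_j\to K_\infty$ and that $|e(u_j)|^2dx$ converges to a measure $\mu$ in $B_1$. The measure $\mu':=\mu\res(B_1\setminus K_\infty)$ vanishes on $K_\infty$, and $\H^n(K_\infty)>0$ by \eqref{e:ahlfors}. By \cite[Theorem 2.56]{AFP} there is $z\in K_\infty$ with $\mu'(B_{z,\rho})=o(\rho^n)$.

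Choose $\rho_k\to0$ such that the sets $K^k:=(K_\infty-z)/\rho_k$ converge. Then choose $j(k)\ge k/\rho_k$ so large that the rescaling of $u_{j(k)}$ from $B_{z,\rho_k}$ to $B_1$ has two properties:
\begin{itemize}
\item in $B_2$, its crack and $K^k$ lie within distance $1/k$ of each other;
\item the integral of its squared strain on $\overline{B_1}\setminus U_{1/k}(K^k)$ is at most $\rho_k^{-n}\mu'(B_{z,2\rho_k})+1/k$.
\end{itemize}
These rescalings, which we call $u_j$ again, form a rigid sequence whose limit $K$ contains $0$. They still have no flat ball in $B_1$ of radius at least $1/j$.

\medskip
\textit{Step 2: a flat ball.} By Proposition~\ref{p:phases}(d), some phase $E_i$ has $\H^n(B_1\cap\pa^*E_i)>0$. At $\H^n$-a.e.\ point of $\pa^*E_i$ the set $K\setminus\pa^*E_i$ has density zero. Choose such a point $y$ with $a^{ik}(y)\ne0$ for all $k\neq i$, and let $\nu$ be the inner normal of $E_i$ at $y$.

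Fix a small $\eta\le\eta_0$. By De Giorgi's structure theorem and the lower bound in \eqref{e:ahlfors}, for all small $\rho$ we have
\[
K\cap B_{y,4\rho}\subset\{x:|(x-y)\cdot\nu|\le4\eta\rho\}.
\]
The part of $B_{y,4\rho}$ above this slab lies in a single phase, and so does the part below it. Since $y\in\pa^*E_i$, the upper phase is $E_i$ and the lower one is some $E_k$ with $k\ne i$. The index $k$ does not depend on $\rho$, because the lower parts for nearby radii overlap.

Take $y_j\in K_j$ converging to $y$, and fix a small $\rho$. For large $j$ we have $\beta(y_j,\rho,\nu)\le5\eta$. Lemma~\ref{l:flat}, applied in $B_{y,4\rho}$, gives $W(y_j,\rho)\le C\eta$ for large $j$.

By \eqref{e:korn} and Proposition~\ref{p:phases}(a), the rigid motions $a^+$ and $a^-$ of $u_j$ at $(y_j,\rho,\nu)$ differ from $a^i_j$ and $a_j^k$ by at most $C\sqrt\rho$ on $B_{y_j,\rho}$, for large $j$. Their gradients therefore differ by at most $C/\sqrt\rho$. With $d_j:=d_j^{ik}$, we conclude that
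\[
\kappa(y_j,\rho,\nu)\le\frac{C\sqrt\rho+\rho\,d_j(|\nabla a^{ik}|+o(1))}{d_j(|a^{ik}(y)|-o(1))-C\sqrt\rho}\,.
\]
Since $\liminf_jd_j>0$ and $a^{ik}(y)\ne0$, the upper limit in $j$ of this ratio tends to $0$ with $\rho$. Choosing first $\eta$ and then $\rho$ small, we see that $B_{y_j,\rho}$ is a flat ball for large $j$. This is a contradiction.

\medskip
\noindent(b): Let $\Sigma$ be the set of points of $K$ which have no neighborhood where $K$ is a $C^{1,\alpha/2}$ hypersurface. It is relatively closed. Fix a compact set $V\subset\Omega$, and $r_0>0$ with $U_{4r_0}(V)\cc\Omega$ and $h(4r_0)\le\min\{c_1,h_0\}$. For $t>0$ let
\[
S_t:=(K\cap V)\setminus\bigcup\big\{B_{y,\rho/128}:B_{y,\rho}\text{ is a flat ball and }\rho\ge t\big\}.
\]
Theorem~\ref{t:eps} gives $\Sigma\cap V\subset S_t$.

Put $m(s):=\H^n(K\cap U_s(S_t))$. For $t/c_1\le s\le r_0$, let $z_1,\dots,z_P$ be a maximal $2s$-separated subset of $S_t$. The density bounds give $cPs^n\le m(s)\le CPs^n$. By (a), each of the disjoint balls $B_{z_l,s}$ contains a flat ball $B_{y,\rho}$ with $\rho\ge c_1s\ge t$. The set $K\cap B_{y,\rho/256}$ has measure at least $cs^n$ and does not meet $U_{c_1s/256}(S_t)$. Hence
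\[
m(c_1s/256)\le(1-c)\,m(s).
\]
Iterating, we get $m(s)\le C_Vs^\gamma$ for $t/c_1\le s\le r_0$, where $\gamma=\gamma(n,\alpha,\A)>0$ and $C_V$ is independent of $t$. So, for small $t$, the set $S_t$ is covered by at most $C_Vt^{\gamma-n}$ balls of radius $Ct$. This proves (b), and also that
\begin{equation}\label{e:mink}
|U_t(S_t)|\le C_Vt^{1+\gamma}.
\end{equation}

\medskip
\noindent(c): A local minimizer solves $\operatorname{div}(\C_xe(u))=0$ in $\Omega\setminus K$. If $B_{y,\rho}$ is flat, then $u$ is of class $H^1$ on each side of the graph of Theorem~\ref{t:eps}, by Korn's inequality. It satisfies the zero traction condition there, since it can be varied on one side only without enlarging the crack.

We use the classical Schauder estimates for this system with H\"older coefficients, in the interior and at a traction-free $C^{1,\alpha/2}$ boundary (cf.\ \cite{ADN,GM}). They bound the supremum of $|e(u)|^2$ on a ball by a constant times its mean on the double ball. Together with \eqref{e:upper} they give
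\begin{itemize}
\item $|e(u)(x)|^2\le C/\rho$ if $B_{x,\rho}\cap K=\emptyset$;
\item $|e(u)|^2\le C/\rho$ a.e.\ on $B_{y,\rho/64}$ if $B_{y,\rho}$ is flat.
\end{itemize}
Let $V'$ be a compact subset of the interior of $V$, let $t$ be small, and let $x\in V'\setminus U_t(S_t)$. Either $\dist(x,K)\ge t/128$, or there is $z\in(K\cap V)\setminus S_t$ with $|x-z|<t/128$. In the second case $x\in B_{y,\rho/64}$ for a flat ball with $\rho\ge t$. So $|e(u)|^2\le C/t$ a.e.\ on $V'\setminus U_t(S_t)$. By \eqref{e:mink},
\[
\big|V'\cap\{|e(u)|^2>C/t\}\big|\le C_Vt^{1+\gamma}\qquad\text{for all small }t,
\]
and $e(u)\in L^p(V')$ for $p<2+2\gamma$.
\end{proof}

\end{document}
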